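\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ddc}{dd^c}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Lip}{Lip}
\begin{document}
\title{The Calabi conjecture for manifolds with\\ generalized corners}
\author{Claude}
\date{Autonomous unpublished manuscript}
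\maketitle

\begin{abstract}
A b-metric on a compact manifold with generalized corners $X$ is a complete Riemannian metric on the interior $X^\circ$, modelled at infinity on a complex of polyhedral cones. We prove an analogue of Yau's theorem for b-metrics, with corners of any codimension $k$.

Suppose $X$ is b-K\"ahler, with a b-holomorphic volume form. Assume that its faces satisfy a connectedness condition, and that one integral vanishes for each face of codimension $k$ or $k-1$. Then there is a unique Ricci-flat K\"ahler metric, equivalent to the given one, whose relative potential has subpolynomial growth. It extends to a continuous b-metric on $X$. The cases $k=0$ and $k=1$ are the compact and asymptotically cylindrical Calabi--Yau theorems.

As applications we obtain complete Calabi--Yau metrics with volume growth $r^k$ on Calabi--Yau fibrations over $\C^k$, and on crepant resolutions of noncompact flat orbifolds. These include complete hyperk\"ahler metrics on the Hilbert schemes of points of $\R^{4-m}\times T^m$ for $m\le 3$.
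\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{s1}

Manifolds with generalized corners, or {\it g-corners}, were introduced by Joyce \cite{Joyc1}. They are locally modelled on the nonnegative parts of affine toric varieties, and have a well behaved b-tangent bundle ${}^bTX$. If $X$ is compact, a metric on ${}^bTX$ is a complete Riemannian metric on the interior $X^\circ$, called a {\it b-metric}. When $X$ is a manifold with boundary, b-metrics are asymptotically cylindrical. In general they look from far away like a complex of polyhedral cones, whose dimension $k$ is the largest codimension of a corner. Joyce \cite[\S4.5.3]{Joyc1} raised the prospect of doing elliptic analysis for such metrics, and Arg\"uz and Joyce \cite{ArJo} have since begun to develop complex geometry on ${}^bTX$.

This paper solves the complex Monge--Amp\`ere equation for Ricci-flat K\"ahler metrics in this class, for all $k$. Here is a first case with $k>1$:

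\begin{ex}
\label{ex1}
Let $F_0,\ldots,F_3$ be general cubic forms on $\C^3$, and set
\[
X^\circ=\bigl\{(z_1,z_2,[y])\in\C^2\times\CP^2:F_0(y)+z_1F_1(y)+z_2F_2(y)+z_1z_2F_3(y)=0\bigr\}.
\]
This elliptic 3-fold is the interior of a compact manifold with corners $X$. There are two boundary faces, $|z_1|=\infty$ and $|z_2|=\infty$, which meet in one corner. At large scales a b-metric on $X$ looks like a quadrant, with coordinates $\log|z_1|,\log|z_2|$. Far from both sides of the quadrant it is modelled on $\R^2\times T^2\times\{F_3=0\}$. Along each side it is modelled on $\R\times S^1\times S$, where $S$ is a rational elliptic surface with a smooth fibre removed.

We will show that $X^\circ$ has complete Ricci-flat K\"ahler metrics of this shape. Along each side they converge to the product of a cylinder and an asymptotically cylindrical Ricci-flat metric on $S$.
\end{ex}

Our main result, Theorem \ref{main}, applies to a compact b-K\"ahler manifold with g-corners $X$ with a b-holomorphic volume form. We ask that $X$ be {\it balanced}. This is a topological condition on the faces, together with one real equation for each face of codimension $k$ or $k-1$. These equations are the ones already met in the compact and asymptotically cylindrical cases. The theorem says that nothing further is needed in higher depth: $X^\circ$ then has a Ricci-flat K\"ahler metric, unique in a natural class, which extends to a continuous b-metric on~$X$.

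We give two families of applications. Theorem \ref{fib} treats the complement of an anticanonical divisor $D_1+\cdots+D_k$ in a compact K\"ahler manifold, where each $D_i$ is a fibre of a map to $\CP^1$. Theorem \ref{orb} treats crepant resolutions of flat orbifolds $(T^m\times\R^k)/\Ga$, whose singular sets may run out to infinity and intersect in complicated ways. It gives complete hyperk\"ahler metrics on $\Hilb^l(\R\times T^3)$, for instance, of real dimension $4l$ and volume growth $r^l$.

The case $k=0$ of Theorem \ref{main} is Yau's theorem \cite{Yau}, which we use. The case $k=1$ belongs to the theory of Tian and Yau \cite{TiYa}, Kovalev \cite{Kova}, and Haskins, Hein and Nordstr\"om \cite{HHN}; see Conlon, Mazzeo and Rochon \cite{CMR} for a treatment using b-geometry. In complex dimension two, metrics of the kinds in Theorem \ref{orb} were constructed by Biquard and Minerbe \cite{BiMi} and Hein \cite{Hein}. We know of no earlier general existence theorem for b-metrics with $k\ge 2$.

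The closest earlier work in higher depth is Joyce's construction of Quasi-ALE metrics on crepant resolutions of $\C^n/\Ga$ \cite{Joyc2}, extended to quasi-asymptotically conical metrics by Conlon, Degeratu and Rochon \cite{CDR}. From these papers we take the plan of solving the equation by induction on the strata at infinity. Their spaces have maximal volume growth, and the corrections made at each stage decay. Ours may be collapsed at infinity, and the spaces transverse to the strata may have linear or quadratic volume growth. Then the corrections need not decay, and may grow logarithmically.

We deal with this by not computing asymptotic expansions at all. The induction records only that the potential grows more slowly than any power of the distance $\rho$. Two observations make this enough. Firstly, if two Ricci-flat potentials differ this slowly on a ball of radius comparable to $\rho$, then all derivatives of their difference are almost as small as $\rho^{-1}$, so they can be glued with an error almost as small as $\rho^{-2}$. Secondly, although the quadratic term of the equation need be no smaller than this pointwise, it is much smaller in the mean. So the error can be removed by a contraction argument in a space defined by $L^p$ averages.

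Section \ref{s2} collects background material, and \S\ref{s3} defines balanced b-K\"ahler manifolds with g-corners. The main results are in \S\ref{s4}, and the two longer proofs are given in~\S\ref{s5}.

\section{Background material}
\label{s2}

\subsection{Manifolds with g-corners}
\label{s21}

We use the notation of \cite[\S3]{Joyc1}. Near a point $x$ of depth $j$, a manifold with g-corners $X$ is modelled on $X_P\times\R^l$ near $(\delta_0,0)$. Here $P$ is a toric monoid of rank $j$ and $X_P=\Hom(P,[0,\infty))$, with monomial functions $\lambda_p$ for $p\in P$. The functions $-\log\lambda_p$ identify $X_P^\circ$ with the vector space $\Hom(P^{\rm gp},\R)$, and ${}^bTX$ is locally trivialized by the constant vector fields on $\Hom(P^{\rm gp},\R)\times\R^l$. A {\it b-tensor\/} is a smooth section of a tensor power of ${}^bTX$ and its dual.

A {\it face\/} of codimension $j$ is a connected component $F$ of the $j$-corners $C_j(X)$. Thus a connected $X$ is a face of itself. A face is {\it minimal\/} if it has no boundary. {\it Throughout, $X$ is compact and connected, and its faces are embedded\/}: the maps $F\to X$ are injective. Then the b-normal bundle of $F$ and its lattice \cite[\S3.6]{Joyc1} are trivial, with fibres $\R^j\supset\Z^j$.

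Any two b-metrics on $X$ are uniformly equivalent. They are complete on $X^\circ$, with positive injectivity radius, and all derivatives of their curvature are bounded. Hence the interior Schauder estimates hold uniformly on unit balls.

\begin{thm}[Kottke \cite{Kott}, following Kottke and Melrose \cite{KoMe}]
\label{res}
There is a compact manifold with ordinary corners $\tilde X$, with embedded faces, and an interior map $\beta:\tilde X\to X$, which over each chart $X_P\times\R^l$ is the toric blow-up given by a subdivision of the cone of\/ $P^\vee$ into smooth cones.
\end{thm}

In particular $\beta$ is a diffeomorphism on interiors, has connected fibres, and identifies ${}^bT\tilde X$ with $\beta^*({}^bTX)$.

\subsection{Some results from geometric analysis}
\label{s22}

Let $(M,g)$ be a complete, connected, noncompact Riemannian manifold. Write $V(x,r)$ for the volume of the ball $B(x,r)$, and $p_s(x,y)$ and $P_s$ for the heat kernel and heat semigroup. Consider the conditions
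\begin{equation}
\label{eqH}
V(x,2r)\le CV(x,r),\qquad \inf_{a\in\R}\int_{B(x,r)}|\phi-a|^2\le Cr^2\int_{B(x,Cr)}|\nabla\phi|^2,
\end{equation}
for all $x,r$ and $\phi$. They depend only on $g$ up to uniform equivalence. They hold if ${\rm Ric}\ge 0$, by the Bishop--Gromov and Buser inequalities.

\begin{thm}[Grigor'yan \cite{Grig}, Saloff-Coste \cite{Salo}]
\label{harn}
Suppose \eqref{eqH} holds.
\smallskip

\noindent{\bf(a)} There are $\alpha\in(0,1)$ and $C>0$ such that, with\/ $q_s(x,y)=CV(x,\sqrt s)^{-1}e^{-d(x,y)^2/Cs}$,
\[
p_s(x,y)\le q_s(x,y),\qquad |p_s(x,y)-p_s(x',y)|\le\bigl(d(x,x')/\sqrt s\,\bigr)^\alpha q_s(x,y),
\]
the second inequality holding when $d(x,x')\le\sqrt s$.
\smallskip

\noindent{\bf(b)} Let $L={\rm div}(A\nabla\,\cdot\,)$ on $B(x,R)$, with $A$ symmetric and $\Lambda^{-1}\le A\le\Lambda$. There are $\alpha\in(0,1)$ and $C>0$, depending only on $M$ and $\Lambda$, such that for $r\le R$
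\[
\osc_{B(x,r)}v\le C(r/R)^\alpha\bigl(\osc_{B(x,R)}v+R^2\sup\nolimits_{B(x,R)}|Lv|\bigr).
\]
\end{thm}

\begin{thm}
\label{ric}
Suppose ${\rm Ric}\ge 0$, and let $p>\dim M$. There is $C=C(p,\dim M)$ such that:
\smallskip

\noindent{\bf(a)} If\/ $v$ is a $C^2$ function on $B=B(x,r)$, then
\[
|\nabla v|(x)\le Cr^{-1}\osc_Bv+Cr\Bigl(V(x,r)^{-1}\int_B|\Delta v|^p\Bigr)^{1/p}.
\]

\noindent{\bf(b)} If\/ $\phi$ is bounded and Lipschitz, then $|P_s\phi-\phi|\le C\sqrt s\Lip\phi$, $|\nabla P_s\phi|\le\Lip\phi$, and\/ $|\Delta P_s\phi|\le Cs^{-1}\sup|\phi|$.
\end{thm}

Part (a) follows from Bochner's formula by Moser iteration; see Dai, Wei and Zhang \cite{DWZ}. Part (b) follows from Bochner's formula and the heat kernel estimates of Li and Yau \cite{LiYa}.

On a complex manifold we write $d^c=\frac i2(\bar\partial-\partial)$, so that $\ddc=i\partial\bar\partial$.

\begin{thm}[Yau \cite{Yau}, Cheng and Yau \cite{ChYa}; see also \cite{TiYa}]
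\label{yau}
Let $(M,\om)$ be a connected K\"ahler $n$-fold, and $f\in C^\infty(M)$.
\smallskip

\noindent{\bf(a)} If $M$ is compact and $\int(e^f-1)\om^n=0$, there is a smooth $u$, unique up to a constant, with $\om+\ddc u>0$ and $(\om+\ddc u)^n=e^f\om^n$.
\smallskip

\noindent{\bf(b)} Suppose $M$ is complete with positive injectivity radius, and that the curvature and $f$ are bounded with all derivatives. For each $\ep\in(0,1]$ there is $u_\ep$, bounded with all derivatives, such that $\om+\ddc u_\ep$ is uniformly equivalent to $\om$ and $(\om+\ddc u_\ep)^n=e^{f+\ep u_\ep}\om^n$. If\/ $\sup|u_\ep|$ is bounded independently of\/ $\ep$, then so are all the other constants in this statement.
\end{thm}

\section{B-K\"ahler manifolds with g-corners}
\label{s3}

\subsection{The basic definitions}

Complex structures on b-tangent bundles were studied by Mendoza \cite{Mend} for manifolds with boundary, and by Arg\"uz and Joyce \cite{ArJo} for g-corners.

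\begin{dfn}
Let $\dim X=2n$. A {\it b-K\"ahler structure\/} on $X$ is a complex structure $J$ on the bundle ${}^bTX$, integrable on $X^\circ$, together with a closed b-form $\om$ of type $(1,1)$ which is positive at every point of $X$. A {\it b-holomorphic volume form\/} is a closed, nowhere vanishing b-form $\Omega$ of type $(n,0)$. We write $\mu=i^{n^2}\Omega\wedge\bar\Omega$. A K\"ahler form $\om'$ on $X^\circ$ with $\om'^n=\mu$ is Ricci-flat.

Norms, covariant derivatives and balls in $X^\circ$ are taken with respect to $\om$ unless we say otherwise. A K\"ahler form $\om'$ on $X^\circ$ is {\it b-bounded\/} if it is uniformly equivalent to $\om$ and all its covariant derivatives are bounded.

We write $\rho\ge 1$ for a function on $X^\circ$ comparable to $1+d(o,\cdot)$, where $o$ is a base point. The notation $O(\rho^{a+})$ means $O(\rho^{a+\ep})$ for every $\ep>0$.
\end{dfn}

\subsection{Normal models of faces}

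Each face of $X$ describes the limit of $X^\circ$ as one goes to infinity in certain directions.

\begin{dfn}
Let $F$ be a face of codimension $j$. The {\it normal model\/} $M_F$ is the set of pairs $(x,\nu)$, where $x\in F^\circ$, and $\nu$ is a monoid morphism to $(\R,+)$ from the germs at $x$ of interior maps $b:X\to[0,\infty)$, with $\nu(b)=-\log b(x)$ whenever $b(x)>0$. It is a principal $\R^j$-bundle over $F^\circ$. Tensors on $M_F$ which are preserved by $\R^j$ are called {\it invariant}. Set $Z_F=M_F/\Z^j$.

A chart $X_P\times\R^l$ at $x$ identifies $M_F$ locally with $\Hom(P^{\rm gp},\R)\times\R^l$, by $\nu\mapsto(\nu(\lambda_p))_{p\in P}$. So a b-tensor on $X$ restricts over $F$ to an invariant tensor on $M_F$. This is the limit of its translates as we go to infinity in the interior of the cone of $P^\vee$, and does not depend on the chart. In particular $J,\om,\Omega$ make $M_F$ and $Z_F$ into K\"ahler $n$-folds with holomorphic volume forms.

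We regard functions on $F$ as invariant functions on $M_F$. For an invariant $2n$-form $\eta$ on $M_F$, we write $\int_F\eta=\int_{Z_F}\eta$.
\end{dfn}

\subsection{The balancing conditions}

\begin{dfn}
\label{bal}
We call $(X,J,\om,\Omega)$ {\it balanced of depth\/} $k$ if conditions (i)--(iii) below hold.
\begin{itemize}
\item[(i)] Every minimal face has codimension $k$. If $F$ is a face of codimension at most $k-2$, then $F^\circ$ has only one end.
\item[(ii)] $\int_E(\om^n-\mu)=0$ for every minimal face $E$.
\end{itemize}
For minimal $E$ the manifold $Z_E$ is compact. So by (ii) and Theorem \ref{yau}(a) there is $u_E\in C^\infty(E)$, unique up to a constant, such that $\om+\ddc u_E$ is a K\"ahler form on $M_E$ with volume form $\mu$. It is invariant by uniqueness.

A face $F$ of codimension $k-1$ is a compact manifold with boundary, whose boundary components are minimal faces. Choose $\tilde u\in C^\infty(F)$ restricting to $u_E$ on each of them, and define the {\it mass\/}
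\[
m(F)=\int_F\bigl((\om+\ddc\tilde u)^n-\mu\bigr).
\]
The integrand decays exponentially on $Z_F$, and by Stokes' Theorem $m(F)$ is independent of $\tilde u$. The last condition is:
\begin{itemize}
\item[(iii)] $m(F)=0$ for every face $F$ of codimension $k-1$.
\end{itemize}
\end{dfn}

In examples, (iii) is arranged by adding a term of linear growth to the K\"ahler potential, as in the asymptotically cylindrical case \cite{HHN}.

\begin{lem}
\label{mass}
Let $F$ be a face of codimension $k-1$ with connected boundary $E$. Near $E$, let $\tau$ be a pluriharmonic function on $M_F$ which is a positive multiple of $-\log x$, for $x$ a defining function of $E$ in $F$. Suppose $\om$ satisfies {\rm(ii)} for $E$. Let $\om'=\om+\ddc(\ell+\psi)$ on $M_F$, where $\psi\in C^\infty(F)$, and $\ell$ is invariant and equals $\beta\tau$ near $E$ for some $\beta\in\R$. Then the mass of $F$ for $\om'$ is $m(F)+c\beta$, where $c>0$ is independent of $\beta,\ell,\psi$.
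\end{lem}

\begin{proof}
Use $\tilde u-\psi$ in place of $\tilde u$ for $\om'$. As $\ddc\ell=0$ near $E$, Stokes' Theorem shows that the masses differ by $n\beta\int_{\tau=T}d^c\tau\wedge(\om+\ddc\tilde u)^{n-1}$, for any large $T$. This integral is positive, as $\om+\ddc\tilde u$ is positive near $E$.
\end{proof}

\section{Calabi--Yau b-metrics}
\label{s4}

\subsection{Existence and uniqueness}

Our main theorem is proved in \S\ref{s51}.

\begin{thm}
\label{main}
Let $X$ be a compact, connected manifold with g-corners, with embedded faces. Let $(J,\om)$ be a b-K\"ahler structure and $\Omega$ a b-holomorphic volume form on $X$, which are balanced of depth $k$. Then there is $u\in C^\infty(X^\circ)$, unique up to a constant, such that $\om_u=\om+\ddc u$ is a b-bounded K\"ahler form and
\[
\om_u^n=\mu,\qquad u=O(\rho^{0+}).
\]
Thus $\om_u$ is a complete Ricci-flat K\"ahler metric with bounded curvature and positive injectivity radius. Its balls of radius $r\ge 1$ have volume comparable to $r^k$.

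Furthermore, $\om_u$ extends to a continuous b-metric on $X$. The restriction of this to each face $F$ is a smooth, invariant K\"ahler form on $M_F$ with volume form $\mu$. When $F$ is minimal, it is $\om+\ddc u_F$.
\end{thm}

\begin{rem}
{\bf(a)} One cannot replace `continuous' by `smooth'. A smooth b-metric approaches its normal models exponentially. But the Eguchi--Hanson metric is an instance of Theorem \ref{orb} below, and it approaches the flat metric like $\rho^{-4}$.
\smallskip

\noindent{\bf(b)} The theorem gives sufficient conditions. We do not treat b-K\"ahler structures whose masses cannot be cancelled as in Lemma \ref{mass}.
\end{rem}

\subsection{Calabi--Yau fibrations over $\C^k$}

\begin{thm}
\label{fib}
Let $\bar X$ be a compact, connected K\"ahler $n$-fold, and $f_1,\ldots,f_k:\bar X\to\CP^1$ be holomorphic maps. Suppose the divisors $D_i=f_i^*(\infty)$ are smooth and meet transversely, that $D=D_1+\cdots+D_k$ is anticanonical, and that all the intersections $D_I=\bigcap_{i\in I}D_i$ are nonempty and connected. Then the restriction to $\bar X\setminus D$ of any K\"ahler class on $\bar X$ contains a complete Ricci-flat K\"ahler metric with bounded curvature, positive injectivity radius, and volume growth $r^k$.
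\end{thm}

\begin{proof}
Let $X$ be the oriented real blow-up of $\bar X$ along $D$. It is a manifold with corners, and ${}^bTX$ is the pullback of $T\bar X(-\log D)$. So a meromorphic $n$-form $\Omega$ with divisor $-D$ is a b-holomorphic volume form.

Put $t_i=\log|f_i|$. For any $\beta_i\in\R$ there is a smooth convex function $q_i$ on $\R$ which is constant near $-\infty$, and equals $t^2+\beta_it$ near $+\infty$. For a K\"ahler form $\bar\om$ on $\bar X$, set
\[
\om=\bar\om+\textstyle\sum_i\ddc q_i(t_i)=\bar\om+\sum_iq_i''(t_i)\,dt_i\wedge d^ct_i.
\]
This is a b-K\"ahler form, since the second term is positive on the kernel of $\bar\om$ in $T\bar X(-\log D)$.

There is one face $F_I$ for each $I\subseteq\{1,\ldots,k\}$, with $M_{F_I}=(\C^*)^I\times D_I^\circ$, where $D_I^\circ=D_I\setminus\bigcup_{j\notin I}D_j$. If $|I|<k$ then $\bigcup_{j\notin I}D_{I\cup\{j\}}$ is connected, so $F_I^\circ$ has one end. This gives Definition \ref{bal}(i). There is only one minimal face, and $\om$ is independent of the $q_i$ there. So we can rescale $\Omega$ to make (ii) hold for all choices of the $q_i$.

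If $I$ omits only the index $i$, then $\om$ on $M_{F_I}$ depends on $q_i$ but not on the other $q_j$. By Lemma \ref{mass} with $\tau=t_i$, there is a value of $\beta_i$ for which $m(F_I)=0$. Choose these values, and apply Theorem \ref{main}.
\end{proof}

\begin{ex}
A general hypersurface of multidegree $(1,\ldots,1,m+1)$ in $(\CP^1)^k\times\CP^m$ with $m\ge 2$ satisfies the hypotheses, by Bertini's Theorem and adjunction. Here $n=k+m-1$, so all dimensions $n>k\ge 1$ occur. Example \ref{ex1} is the case $k=m=2$.
\end{ex}

\subsection{Crepant resolutions of flat orbifolds}
\label{s43}

Let $A=\C^n/\Lambda$, where $\Lambda$ is a discrete subgroup, with its flat K\"ahler form $\om_0$ and constant volume form $\Omega_0$. Isometrically $A=T\times\R^k$ for a flat torus $T$. Let $\Ga$ be a finite group of holomorphic isometries of $A$ preserving $\Omega_0$. Then $\Ga$ respects the splitting, and after a translation it acts linearly on $\R^k$.

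We call a crepant resolution $\pi:X^\circ\to A/\Ga$ {\it projective\/} if there is a divisor $D$ supported on the exceptional set such that $-D$ is $\pi$-ample. The next theorem is proved in \S\ref{s52}.

\begin{thm}
\label{orb}
Suppose $\Ga$ acts faithfully on $\R^k$ and preserves a lattice in it. Let $\pi:X^\circ\to A/\Ga$ be a projective crepant resolution. Then $X^\circ$ is the interior of a compact manifold with g-corners $X$, which for each small $\ep>0$ has a balanced b-K\"ahler structure of depth $k$ in the class $\pi^*[\om_0]-\ep[D]$. So this class contains a complete Ricci-flat K\"ahler metric with volume growth $r^k$, which is flat on the minimal faces.

If $A$ has a $\Ga$-invariant flat hyperk\"ahler structure extending $\om_0$ and its complex structure, then these metrics are hyperk\"ahler.
\end{thm}

When $\Lambda=0$, Ricci-flat metrics on such resolutions are due to Joyce \cite{Joyc2}, who does not need an invariant lattice.

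\begin{cor}
Let $S=\C^2/\Lambda$, where $\Lambda$ is discrete of rank $m\le 3$. Then for each $l\ge 1$ the Hilbert scheme (Douady space) $\Hilb^l(S)$ has complete hyperk\"ahler metrics with bounded curvature and volume growth $r^{l(4-m)}$.
\end{cor}

\begin{proof}
Take $A=S^l$ and $\Ga$ the symmetric group. It acts faithfully on $\R^{l(4-m)}$ by permutation matrices. The Hilbert--Chow morphism is a projective crepant resolution of $A/\Ga$; see \cite{Beau}.
\end{proof}

\section{Proofs of theorems in \S\ref{s4}}
\label{s5}

We write $a\ls b$ if $a\le Cb$ for a constant $C$ independent of the point and of any scale parameters. The letter $c$ denotes small positive constants.

\subsection{Proof of Theorem \ref{main}}
\label{s51}

\subsubsection{Reduction to ordinary corners}
\label{s511}

Suppose first that $X$ has ordinary corners. For a face $F$ of codimension $j$, boundary defining functions identify $M_F$ with $F^\circ\times\R^j$. So $Z_F$ is the interior of the compact manifold with corners $X_F=F\times T^j$. The restrictions of $J,\om,\Omega$ make $X_F$ balanced of depth $k-j$, as its faces and their integrals are those of $X$ contained in $F$. For ordinary corners we will prove Theorem \ref{main} together with:
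\begin{itemize}
\item[$(*)$] The restriction of $\om_u$ to $F$ is the form given by Theorem \ref{main} for $X_F$.
\end{itemize}

Let us see that this suffices. For general $X$, take $\beta:\tilde X\to X$ as in Theorem \ref{res}, and pull back $J,\om,\Omega$. If $\tilde F$ is a face of $\tilde X$ of codimension $\tilde\jmath$, then $\beta$ maps $\tilde F^\circ$ onto $F^\circ$ for a face $F$ of some codimension $j\ge\tilde\jmath$. The local description of $\beta$ gives $M_{\tilde F}=M_F$, with $\R^{\tilde\jmath}\subseteq\R^j$. So $\tilde F^\circ$ is an $\R^{j-\tilde\jmath}$-bundle over $F^\circ$.

The maximal cones of the subdivision have dimension $k$, so the minimal faces of $\tilde X$ have codimension $k$, and they satisfy (ii). If $\tilde\jmath\le k-2$, then either $j=\tilde\jmath$, or $j-\tilde\jmath\ge 2$, or $j-\tilde\jmath=1$ and $F^\circ$ is noncompact. In each case $\tilde F^\circ$ has one end. If $\tilde\jmath=k-1$, then either $j=k-1$ and $m(\tilde F)=m(F)$, or $F$ is minimal and we may take $\tilde u=u_F$, giving $m(\tilde F)=0$. Thus $\tilde X$ is balanced.

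Everything now follows from the theorem for $\tilde X$, except that $\om_u$ is so far only continuous on $\tilde X$. Each element of $\R^j$ acts on $Z_{\tilde F}$ preserving $J,\om,\mu$, and moves points a bounded distance. By $(*)$ and uniqueness it preserves the restriction of $\om_u$. So on each fibre of $\beta$, the section $\om_u$ of $\beta^*\Lambda^2({}^bT^*X)$ takes only finitely many values. As the fibres are connected, $\om_u$ descends to a continuous section on $X$.

From now until the end of \S\ref{s51}, $X$ has ordinary corners. We use induction on $k$. The case $k=0$ is Theorem \ref{yau}(a), so let $k\ge 1$.

\subsubsection{Local solutions at infinity}

Let $H_1,\ldots,H_N$ be the faces of codimension one. Choose defining functions $x_a:X\to[0,1]$ for them, and collars $\{x_a<e^{-1}\}\cong H_a\times[0,e^{-1})$. Put $t_a=-\log x_a$. The collar identifies $\{t_a>1\}\subset X^\circ$ with an open set in $M_a:=M_{H_a}=H_a^\circ\times\R$. Under this identification $J,\om,\mu$ differ from their models by $O(e^{-t_a})$, with all derivatives.

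We take $\rho=1+\sum_at_a$. It is proper, and its derivatives are bounded. Let $\xi=\sum_a\chi(t_a)\,\partial/\partial t_a$, where $\chi$ vanishes on $(-\infty,T]$ and equals $1$ on $[T+1,\infty)$, for $T$ large. Then $\xi$ is bounded, and $\xi\rho\ge\frac12$ where $\rho$ is large. Hence $\rho$ is comparable to $1+d(o,\cdot)$, and $\{\rho\ge R\}\cong\{\rho=R\}\times[R,\infty)$ for large $R$. If $k\ge 2$, Definition \ref{bal}(i) shows that the sets $\{R\le\rho\le R'\}$ are connected for large $R$.

By induction, Theorem \ref{main} holds for $X_{H_a}$. Lift its solution to a function $u_a$ on $M_a$, and write $g_a$ for the resulting complete Ricci-flat metric on $M_a$. By uniqueness, $g_a$ is invariant. Regard $u_a$ as a function on $\{t_a>1\}\subset X^\circ$. It is $O(\rho^{0+})$, and by Schauder estimates so are its derivatives. Set
\[
U_a(s)=\{t_a\ge s\rho\},\qquad \om_a=\om+\ddc u_a .
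\]
Fix $s>0$. On $U_a(s)$, outside a compact set, $\om_a$ is a b-bounded K\"ahler form. Its metric differs from $g_a$ by $O(e^{-c\rho})$, and
\begin{equation}
\label{eqloc}
\om_a^n=\bigl(1+O(e^{-c\rho})\bigr)\mu ,
\end{equation}
both estimates holding with all derivatives. Define $\Delta_a$ by $\Delta_av\cdot\om_a^n=n\,\ddc v\wedge\om_a^{n-1}$. It is a constant multiple of the Laplacian of $\om_a$.

Every point with $\rho\ge 2$ lies in some $U_a(1/2N)$. If $x\in U_a(s)$, then $B(x,c\rho(x))\subset U_a(s/2)$ for small $c$ depending on $s$. We call such balls, and concentric smaller balls, {\it remote}. They are uniformly comparable to balls in $(M_a,g_a)$.

\begin{lem}
\label{geom}
The volume $V(x,r)$ is comparable to $r^k$, for all $x\in X^\circ$ and $r\ge 1$. If $k\ge 2$ then $X^\circ$ satisfies \eqref{eqH}.
\end{lem}

\begin{proof}
The metric $g_a$ is uniformly equivalent to a product metric on $H_a^\circ\times\R$. So by induction the volume estimate holds in $M_a$, and hence for remote balls. Balls of bounded radius are dealt with by bounded geometry. Any other ball of radius $r$ lies in $\{\rho\le Cr\}$, which has volume $O(r^k)$ as one sees in charts. By flowing along $\xi$, it also contains a remote ball of radius $cr$. This proves the first statement, and volume doubling.

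The Poincar\'e inequality holds on remote balls because $g_a$ is Ricci-flat. It remains to prove it for the sets $\{\rho\le 2^J\}$, which we do by a chaining argument as in Grigor'yan and Saloff-Coste \cite{GrSC}. Fix a large $j_0$. Let $S_j=\{2^j\le\rho\le 2^{j+2}\}$ for $j>j_0$, and $S_{j_0}=\{\rho\le 2^{j_0+2}\}$. Let $\phi_j$ be the mean of $\phi$ on $S_j$, and $e$ the $L^2$ norm of $\nabla\phi$ on $\{\rho\le 2^{J+3}\}$.

For $j>j_0$ the set $S_j$ is connected, and is covered by a bounded number of remote balls of radius $c2^j$. Hence $\int_{S_j}|\phi-\phi_j|^2\ls 4^je^2$ for $j_0\le j\le J$, and so $|\phi_j-\phi_{j+1}|\ls 2^{j(1-k/2)}e$ for $j<J$. As $k\ge 2$ this gives $\int_{S_j}|\phi-\phi_J|^2\ls 4^j(1+J-j)^2e^2$. The sum over $j\le J$ is $O(4^Je^2)$.
\end{proof}

The next lemma is the first observation of \S\ref{s1}.

\begin{lem}
\label{comp}
Let $v=u_b-u_a$ and $W(s)=U_a(s)\cap U_b(s)$. Alternatively, let $v=u-u_a$ and $W(s)=U_a(s)$, where $\om_u$ is b-bounded, $\om_u^n=\mu$ and $u=O(\rho^{0+})$. Then on each $W(s)$, as $\rho\to\infty$,
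\[
|\nabla^jv|=O(\rho^{-1+})\quad\text{for all } j\ge 1,\qquad \Delta_av=O(\rho^{-2+}).
\]
\end{lem}

\begin{proof}
Write $\om'=\om_a+\ddc v$ and $\Theta=\sum_{i=0}^{n-1}\om_a^i\wedge\om'^{\,n-1-i}$. By \eqref{eqloc},
\begin{equation}
\label{eqlin}
\ddc v\wedge\Theta=\om'^n-\om_a^n=O(e^{-c\rho}),\qquad |\Delta_av|\ls|\ddc v|^2+e^{-c\rho}.
\end{equation}
As $\Theta$ is closed and uniformly equivalent to $\om^{n-1}$, the first equation is uniformly elliptic and in divergence form. Its coefficients are bounded with all derivatives. Apply Theorem \ref{harn}(b) in $M_a$. There is $\alpha\in(0,1)$ such that for any $\ep>0$ and any remote ball $B(x,r)$ with $x\in W(s)$,
\begin{equation}
\label{eqosc}
\osc_{B(x,r)}v\ls\rho^\ep(r/\rho)^\alpha,\qquad\text{where }\rho=\rho(x).
\end{equation}
Fix $\ep<\alpha/4$. Let $\mathcal S(b)$ be the statement that $|\nabla^jv|\ls\rho^{-b}$ on $W(s)$, for all $j\ge 1$ and $s>0$. Equation \eqref{eqosc} with $r=1$ and Schauder estimates give $\mathcal S(\alpha-\ep)$.

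Suppose $\mathcal S(b)$ holds with $\ep\le b\le 1-3\ep/\alpha$, and put $r=\rho^{b-\ep}$. Then \eqref{eqosc} gives $\osc_{B(x,r)}v\ls\rho^{-2\ep}$. By \eqref{eqlin}, the Laplacian of $v$ for $g_a$ is $O(\rho^{-2b})$ on this ball. So Theorem \ref{ric}(a) in $M_a$ gives
\[
|\nabla v|(x)\ls r^{-1}\rho^{-2\ep}+r\rho^{-2b}=2\rho^{-b-\ep}.
\]
Schauder estimates for $v-v(x)$ now give $\mathcal S(b+\ep)$. After finitely many steps we have $\mathcal S(1-3\ep/\alpha)$. As $\ep$ is arbitrary this proves the first estimate, and the second follows from \eqref{eqlin}.
\end{proof}

\subsubsection{An approximate solution}

\begin{prop}
\label{app}
There is $u_1=O(\rho^{0+})$ on $X^\circ$ such that $\om_1=\om+\ddc u_1$ is a b-bounded K\"ahler form, with $|\nabla^j(\om_1-\om_a)|=O(\rho^{-1+})$ on each $U_a(s)$ for all $j\ge 0$. The function $f=\mu/\om_1^n-1$ satisfies
\[
f=O(\rho^{-2+}),\qquad |\nabla^jf|=O(\rho^{-1+})\quad\text{for all } j\ge 1.
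\]
If $k=1$ we may take $u_1=u_a$ near $H_a$, so that $f$ and its derivatives are $O(e^{-\rho})$.
\end{prop}

\begin{proof}
Functions of $t_a/\rho$ have Laplacian only $O(\rho^{-1})$, which is too large for patching. So we first make better cutoff functions, in the spirit of Cheeger and Colding \cite{ChCo}.

For each $a$ and each large $R\in 2^{\mathbb N}$, choose $\phi:M_a\to[0,1]$ with $\Lip\phi\ls R^{-1}$, which equals $1$ on $U_a(1/2N)\cap\{R\le\rho\le 2R\}$ and is supported in $U_a(1/4N)\cap\{R/2\le\rho\le 4R\}$. Let $w=P_{\delta R^2}\phi$, using the heat semigroup of $g_a$. By Theorem \ref{ric}(b), for a fixed small $\delta$ we have
\[
|w-\phi|\le\tfrac14,\qquad |\nabla w|\ls R^{-1},\qquad |\Delta_{g_a}w|\ls R^{-2}.
\]
Parabolic interior estimates at unit scale then give $|\nabla^jw|\ls R^{-1}$ for all $j\ge 1$. Let $\eta_{a,R}=\psi(w)$, where $\psi:\R\to[0,1]$ is smooth, vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac34,\infty)$. Then $\eta_{a,R}$ obeys the same derivative bounds as $w$, and agrees with $\phi$ wherever $\phi$ is $0$ or $1$.

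The supports have bounded overlap, and $\sum\eta_{a,R}\ge 1$ where $\rho$ is large. Dividing by this sum gives a partition of unity $\chi_{a,R}$ near infinity. By Lemma \ref{comp} we have $\om_a-\om_b=O(\rho^{-1+})$ on overlaps. So on $U_a(s)$,
\[
|\nabla^j\chi_{b,R}|\ls\rho^{-1}\quad\text{for } j\ge 1,\qquad \Delta_a\chi_{b,R}=O(\rho^{-2+}).
\]
Set $\hat u=\sum_{b,R}\chi_{b,R}u_b$. On $U_a(s)$ we have $\hat u-u_a=\sum\chi_{b,R}(u_b-u_a)$. Hence Lemma \ref{comp} gives
\[
|\nabla^j(\hat u-u_a)|=O(\rho^{-1+})\quad\text{for } j\ge 1,\qquad \Delta_a(\hat u-u_a)=O(\rho^{-2+}).
\]
With \eqref{eqloc}, this gives the required estimates for $\om+\ddc\hat u$ outside a compact set.

Finally let $u_1=\chi(\rho/R_0)\hat u$, where $\chi:\R\to[0,1]$ vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Then $\om_1$ differs from a convex combination of $\om$ and $\om+\ddc\hat u$ by $O(R_0^{-1+})$, so it is positive for large $R_0$. If $k=1$ the $H_a$ are disjoint, and $\hat u=u_a$ near $H_a$. In this case $u_a$ is bounded and $\rho-t_a$ is bounded near $H_a$, so the errors are $O(e^{-\rho})$.
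\end{proof}

Define $\Delta_1$ and $Q$ by
\[
\Delta_1w\cdot\om_1^n=n\,\ddc w\wedge\om_1^{n-1},\qquad (\om_1+\ddc w)^n=\bigl(1+\Delta_1w+Q(w)\bigr)\om_1^n .
\]
Then $Q(w)$ is a polynomial in $\ddc w$ with no constant or linear term. We have to solve $\Delta_1w+Q(w)=f$.

\subsubsection{The linearized equation}

Suppose $k\ge 2$. Fix $p=4n$, and write $A_R=\{R\le\rho\le 2R\}$. For $0\le\ga<1$, let $\mathcal E_\ga$ be the Banach space of functions $\phi$ on $X^\circ$ for which
\[
\|\phi\|_\ga=\sup_{R\ge 1}R^{2-\ga-k/p}\|\phi\|_{L^p(A_R)}+\sup_{x}\rho(x)^{1-\ga}\|\phi\|_{C^{1/2}(B(x,1))}
\]
is finite. The first term asks that $\phi=O(\rho^{-2+\ga})$ in the mean. By Proposition \ref{app}, $f\in\mathcal E_\ga$ for all $\ga>0$.

\begin{prop}
\label{lin}
There are $\ga_1\in(0,1/2p]$ and a linear map $G$ on $\mathcal E_{\ga_1}$ with $\Delta_1G\phi=\phi$, such that for each $0<\ga\le\ga_1$, the function $w=G\phi$ satisfies
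\begin{gather}
|w|\ls\rho^\ga\|\phi\|_\ga,\qquad \|\nabla w\|_{C^{1,1/2}(B(x,1))}\ls\rho(x)^{-1+2\ga}\|\phi\|_\ga,
\label{eqG1}\\
\|\ddc w\|_{L^{2p}(A_R)}^2\ls R^{k/p-2}\|\phi\|_\ga^2 .
\label{eqG2}
\end{gather}
\end{prop}

\begin{proof}
Let $P_s=e^{s\Delta_1}$. By Lemma \ref{geom}, Theorem \ref{harn}(a) applies to it, with some exponent $\alpha$. Take $\ga_1=\min(\alpha/2,1/2p)$, and define
\[
G\phi(x)=-\int_0^\infty\bigl(P_s\phi(x)-P_s\phi(o)\bigr)\,ds .
\]
Suppose $\|\phi\|_\ga\le 1$. Write $R=\rho(x)$ and $\Phi(x,s)=\int q_s(x,y)|\phi(y)|\,dy$. As $k-2+\ga>0$,
\begin{equation}
\label{eqL1}
\int_{\{\rho\le\lambda\}}|\phi|\ls\lambda^{k-2+\ga}\qquad\text{for }\lambda\ge 1 .
\end{equation}
We claim that
\[
\Phi(x,s)\ls\begin{cases}1,&s\le 1,\\ (R^2/s)^{k/2p}R^{-2+\ga},&1\le s\le R^2,\\ s^{-1+\ga/2},&s\ge R^2.\end{cases}
\]
The first line holds as $\phi$ is bounded, and the third follows from \eqref{eqL1}. For the second, use H\"older's inequality on $B(x,cR)$. The rest of $X^\circ$ contributes at most a multiple of $s^{-k/2}e^{-cR^2/s}R^{k-2+\ga}\ls R^{-2+\ga}$, by \eqref{eqL1}.

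Since $k<2p$, the part of the integral defining $G\phi(x)$ with $s\le CR^2$ is $O(R^\ga)$. For $s\ge CR^2$ the integrand is $O\bigl((R/\sqrt s)^\alpha s^{-1+\ga/2}\bigr)$. As $\ga<\alpha$, this also contributes $O(R^\ga)$. So $w=G\phi$ is defined and $|w|\ls\rho^\ga$. As $P_s\phi\to 0$ locally uniformly when $s\to\infty$, we have $\Delta_1w=\phi$.

Write $\mathcal N(x)=\|\nabla w\|_{C^{1,1/2}(B(x,1))}$. Schauder estimates give $\mathcal N\ls\rho^\ga$, and also
\[
\mathcal N(x)\ls\sup\nolimits_{B(x,2)}|\nabla w|+\rho(x)^{-1+\ga}.
\]
Suppose $\mathcal N\ls\rho^b$ for some $b$. Let $x\in U_a(1/2N)$ with $\rho(x)$ large, and put $r=\rho^{1-\ga/2}$. On $B(x,r)$ the metric of $\om_1$ differs from $g_a$ by $O(\rho^{-1+\ga/4})$, with derivatives. So the Laplacian of $w$ for $g_a$ is a constant multiple of $\phi$ plus $O(\rho^{b-1+\ga/4})$. Theorem \ref{ric}(a) in $M_a$ gives
\[
|\nabla w|(x)\ls r^{-1}\rho^\ga+r(\rho/r)^{k/p}\rho^{-2+\ga}+r\rho^{b-1+\ga/4}\ls\rho^{-1+3\ga/2}+\rho^{b-\ga/4}.
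\]
Finitely many such steps, starting from $b=\ga$, prove \eqref{eqG1}.

If $n=1$ then $\ddc w=\phi\,\om_1$. If $n\ge 2$, then $(\ddc w)^2\wedge\om_1^{n-2}$ is a positive constant times $\bigl((\Delta_1w)^2-|\ddc w|_{\om_1}^2\bigr)\om_1^n$. Let $\chi$ be a cutoff function equal to $1$ on $A_R$, supported in $\{R/2\le\rho\le 4R\}$, with $|\nabla\chi|\ls R^{-1}$. Multiply by $\chi^2$, integrate by parts once, and use the Cauchy--Schwarz inequality. In either case we find
\[
\int\chi^2|\ddc w|^2\ls\int\chi^2\phi^2+\int|\nabla\chi|^2|\nabla w|^2\ls R^{k-4+4\ga}.
\]
Combining this with $|\ddc w|\ls R^{-1+2\ga}$ on $A_R$ gives $\int_{A_R}|\ddc w|^{2p}\ls R^{k-2p-2+4\ga p}$. As $4\ga p\le 2$, equation \eqref{eqG2} follows.
\end{proof}

Equation \eqref{eqG2} is the second observation of \S\ref{s1}.

\subsubsection{An exact solution outside a compact set}

\begin{prop}
\label{ext}
There is $u_2=O(\rho^{0+})$ on $X^\circ$ such that $\om_2=\om+\ddc u_2$ is a b-bounded K\"ahler form, and $\om_2^n-\mu$ has compact support and integral zero.
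\end{prop}

\begin{proof}
First let $k\ge 2$, and put $\ga=\ga_1$. If $\phi,\phi'$ lie in the unit ball of $\mathcal E_\ga$, then \eqref{eqG1}--\eqref{eqG2} and H\"older's inequality give
\begin{equation}
\label{eqQ}
\|Q(G\phi)-Q(G\phi')\|_0\ls\|\phi-\phi'\|_\ga .
\end{equation}
Let $\chi_R=\chi(\rho/R)$, with $\chi$ as at the end of the proof of Proposition \ref{app}. Choose $\psi_R$ supported in $A_R$, with $\int\psi_R\,\om_1^n=1$, whose derivatives of all orders $j\ge 0$ are $O(R^{-k})$. Define
\[
\Pi_Rh=\chi_Rh+\psi_R\int_{X^\circ}(1-\chi_R)h\,\om_1^n .
\]
Then $\Pi_Rh-h$ has compact support and integral zero. By \eqref{eqL1} with $\ga/2$ in place of $\ga$, we have $\|\Pi_Rh\|_\ga\ls R^{-\ga/2}\|h\|_{\ga/2}$. So by \eqref{eqQ}, for large $R$ the map
\[
\phi\longmapsto\Pi_R\bigl(f-Q(G\phi)\bigr)
\]
is a contraction of the unit ball of $\mathcal E_\ga$. Its fixed point $\phi$ has norm $O(R^{-\ga/2})$.

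Put $w=G\phi$ and $u_2=u_1+w$. By \eqref{eqG1}, $\ddc w$ is uniformly small, so $\om_2$ is uniformly equivalent to $\om$. The function $w$ solves the uniformly elliptic equation $\Delta_1w+\chi_RQ(w)=\chi_Rf+\lambda\psi_R$ for a constant $\lambda$. So by \eqref{eqG1} and Schauder estimates, $w$ is smooth and $\om_2$ is b-bounded. With $h=f-Q(w)$ we have $\om_2^n-\mu=(\Pi_Rh-h)\om_1^n$, which has compact support and integral zero. Also $Q(w)\in\mathcal E_0$ by \eqref{eqQ}. Hence $\phi\in\mathcal E_{\ga'}$ for every $\ga'>0$, and $w=O(\rho^{0+})$ by \eqref{eqG1}.

Now let $k=1$. Then $\int f\,\om_1^n=-m(X)=0$ by Definition \ref{bal}(iii). The Laplacian $\Delta$ of the K\"ahler metric $g_a$, normalized like $\Delta_1$, is a translation-invariant elliptic operator on the cylinder $M_a$. So for all $\delta$ outside a discrete set, it is an isomorphism $e^{-\delta t_a}C^{2,1/2}\to e^{-\delta t_a}C^{0,1/2}$; see \cite{LoMc} and \cite[\S2]{HHN}. Fix such a $\delta\in(0,1)$. Let $\chi$ be a function of $t_a-R$, vanishing for $t_a\le R$ and equal to $1$ for $t_a\ge R+1$. The coefficients of $\Delta_1-\Delta$ and the function $f$ are $O(e^{-t_a})$. So for large $R$ the equation
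\[
\Delta w_a=\chi\cdot\bigl(f-Q(w_a)-(\Delta_1-\Delta)w_a\bigr)
\]
has a small solution in $e^{-\delta t_a}C^{2,1/2}$, by the contraction principle. It is smooth, with all derivatives $O(e^{-\delta t_a})$. Let $u_2=u_1+\sum_a\chi w_a$. Then $\om_2^n=\mu$ where some $t_a\ge R+1$, and $\int(\om_2^n-\mu)=\int(\om_1^n-\mu)=0$ by Stokes' Theorem.
\end{proof}

\subsubsection{Removing the remaining error}

The next step follows the method of Tian and Yau \cite{TiYa}. We give the short argument, as it does not depend on $k$.

\begin{prop}
\label{cpt}
There is a bounded smooth function $u_3$ such that $\om_2+\ddc u_3$ is a b-bounded K\"ahler form with volume form $\mu$.
\end{prop}

\begin{proof}
Write $\mu=e^h\om_2^n$. Then $\int(e^h-1)\om_2^n=0$, and $h$ is supported in a compact, connected, smoothly bounded domain $K$. Let $v=u_\ep$ be given by Theorem \ref{yau}(b) for $\om_2,h$. It suffices to bound $\sup|v|$ independently of $\ep$, for then a subsequence converges to the required $u_3$ as $\ep\to 0$.

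Set $\Theta=\sum_i\om_2^i\wedge(\om_2+\ddc v)^{n-1-i}\ge\om_2^{n-1}$, so that $\ddc v\wedge\Theta=(e^{h+\ep v}-1)\om_2^n$. Outside $K$ this is a linear equation $Lv=av$, with $L$ uniformly elliptic and $a$ bounded below by a positive constant, depending on $\ep$. The functions $e^{\pm\eta\rho}$ are supersolutions for small $\eta$. So $v$ and its derivatives decay exponentially, which justifies the integrations by parts below. By the maximum principle, $\sup|v|=\sup_K|v|$, and if $v$ has one sign on $K$ then it has that sign, or is zero, everywhere. But
\[
\int e^h(e^{\ep v}-1)\om_2^n=\int\ddc v\wedge\Theta-\int(e^h-1)\om_2^n=0 .
\]
Hence $v$ vanishes somewhere on $K$.

Let $\theta:\R\to\R$ be increasing and $C^1$. As $\theta(v)-\theta(0)$ has the sign of $v$,
\[
\int\theta'(v)\,dv\wedge d^cv\wedge\Theta=\int\bigl(\theta(v)-\theta(0)\bigr)(1-e^{h+\ep v})\om_2^n\le\int\theta(v)(1-e^h)\om_2^n .
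\]
Let $\bar v$ be the mean of $v$ on $K$, and $v'=v-\bar v$. Taking $\theta(v)=v'|v'|^{q-2}$ for $q\ge 2$ gives
\[
\int_K\bigl|\nabla|v'|^{q/2}\bigr|^2\le Cq\int_K|v'|^{q-1},
\]
with $C$ independent of $q,\ep$. The case $q=2$ and the Poincar\'e inequality on $K$ bound $\|v'\|_{L^2(K)}$. Moser iteration with the Sobolev inequality on $K$ then bounds $\sup_K|v'|$. Since $v$ has a zero on $K$, this bounds $\sup|v|$.
\end{proof}

\subsubsection{End of the proof}

The function $u=u_2+u_3$ is a solution, and the volume estimate is Lemma \ref{geom}.

Let $u'$ be another solution and $v=u-u'$. Then $\ddc v\wedge\Theta=0$, where $\Theta=\sum_i\om_u^i\wedge\om_{u'}^{n-1-i}$ is closed and uniformly equivalent to $\om^{n-1}$. If $k\ge 2$, Lemma \ref{geom} and Theorem \ref{harn}(b) give $\osc_{B(o,r)}v\ls(r/R)^\alpha R^{\alpha/2}$ for all $R\ge r\ge 1$. If $k=1$, Caccioppoli's inequality gives $\int_{\{\rho\le R\}}|\nabla v|^2\ls R^{-2}\int_{\{\rho\le 2R\}}v^2=O(R^{-1+})$. In both cases, letting $R\to\infty$ shows that $v$ is constant.

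By induction, the K\"ahler form of $g_a$ extends to a continuous section $\sigma_a$ of $\Lambda^2({}^bT^*X)$ over $H_a$. By Lemma \ref{comp}, $\om_u$ differs from this K\"ahler form by $O(\rho^{-1+})$ on each $U_a(s)$. Let $x$ be a boundary point of $X$, and let $x_i\to x$ with $x_i\in X^\circ$. If all the $x_i$ lie in one $U_a(s)$, then $x\in H_a$ and $\om_u(x_i)\to\sigma_a(x)$. Taking a sequence along which the $t_a$ with $x\in H_a$ are all equal, we see that $\sigma_a(x)$ is independent of $a$. Any sequence $x_i\to x$ has a subsequence in a single $U_a(1/2N)$. Hence $\om_u$ extends continuously to $X$, with restriction $\sigma_a$ to $H_a$. This and induction give $(*)$, and with it the last part of the theorem.\hfill$\square$

\subsection{Proof of Theorem \ref{orb}}
\label{s52}

\subsubsection{The compactification}

Write $t:A\to\R^k$ for the projection, and fix a $\Ga$-invariant lattice in $\R^k$. Take a complete, $\Ga$-invariant rational fan, and let $\Sigma$ be its barycentric subdivision. Then the stabilizer $\Ga_\sigma$ of a cone $\sigma\in\Sigma$ fixes $\sigma$ pointwise, and distinct faces of a cone lie in distinct $\Ga$-orbits. In particular, the fixed subspace of each element of $\Ga$ is a union of cones. Let $\hat A$ be the product of $T$ with the nonnegative part of the toric variety of $\Sigma$. It is a compact manifold with g-corners with interior $A$, on which $\Ga$ acts.

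Let $y\in\hat A$ lie in the stratum of $\sigma$, with stabilizer $H\subseteq\Ga_\sigma$. Split $\C^n=V^H\oplus V_H$ into the fixed space of $H$ and its orthogonal complement. Then $\langle\sigma\rangle\subseteq V^H$. A small neighbourhood of $y$ meets $A$ in a set $W\times B$. Here $B$ is a ball in $V_H$, and $W\subset V^H$ is the product of a translate of the interior of $\sigma$ with a ball.

Holomorphic forms on the smooth part of a quotient singularity extend to any resolution \cite{Stee}. Apply this to the contractions of $\Omega_0$ with constant vector fields in $V^H$. Since $\Omega_0$ extends to a nowhere vanishing form $\Omega$ on $X^\circ$, these vector fields lift to $X^\circ$. Their flows identify the part of $X^\circ$ over $W\times B/H$ with $W\times Z$, for a resolution $Z\to B/H$. The divisor $D$ is pulled back from $Z$.

We compactify $W\times Z$ in the directions of $\sigma$, just as $W$ is compactified in $\hat A$. These charts are compatible, since the charts at nearby points use the flows of subspaces of $V^H$. They give a compact manifold with g-corners $X$, with a proper map to $\hat A/\Ga$. Its faces correspond to $\Ga$-orbits of cones $\sigma$, and are embedded by the choice of $\Sigma$. The face $F$ of $\sigma$ has codimension $\dim\sigma$, and $M_F$ is a crepant resolution of $A/\Ga_\sigma$. Its interior $F^\circ$ maps properly onto $\sigma^\perp/\Ga_\sigma$ with connected fibres. So Definition \ref{bal}(i) holds.

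Call a tensor on $X^\circ$ or $A$ {\it adapted\/} if near each point of each stratum $\sigma$ it is invariant under translation by $\langle\sigma\rangle$. Smooth adapted tensors extend to b-tensors. For example, $J$ and $\Omega$ are adapted. The cones $\sigma$ are simplicial, so adapted bump functions exist: multiply a bump function in the other variables by functions of the linear coordinates on $\sigma$ which are constant near $+\infty$. So there are adapted partitions of unity on $\hat A$ and on $X$.

\subsubsection{The b-K\"ahler forms}

For each $s\in\Ga$ acting on $\R^k$ as a reflection, let $\alpha_s$ be a unit linear form vanishing on its mirror. Given real numbers $\beta_s$ depending only on the conjugacy class of $s$, set
\[
\ell=\textstyle\sum_s\beta_s\,q(\alpha_s\circ t),\qquad \om_\beta=\om_0+\ddc\ell .
\]
Here $q$ is smooth and even, $q(x)=|x|$ for large $|x|$, and $q''$ is so small that $\om_\beta\ge\frac12\om_0$. The form $\om_\beta$ is $\Ga$-invariant and adapted.

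Cover $\hat A/\Ga$ by finitely many small neighbourhoods as above, indexed by $y$. Let $\chi_y$ be a subordinate partition of unity, given by $\Ga$-invariant adapted smooth functions on $\hat A$. As $-D$ is $\pi$-ample, there are functions $\phi_y$ on the corresponding $Z$, smooth away from $D$, such that $\ddc\phi_y$ extends to a K\"ahler form on $Z$, and $\phi_y-\frac1{2\pi}\log|\zeta|^2$ is smooth for local equations $\zeta$ of $D$. Put $\phi=\sum_y\chi_y\phi_y$.

Fix a Hermitian b-form $\eta$ on $X$. Away from the exceptional set, $\sum_y\chi_y\ddc\phi_y+\pi^*\om_0\ge c\eta$. The differences $\phi_y-\phi_{y'}$ are smooth and adapted on $X$, and the derivatives of the $\chi_y$ are bounded with respect to $\om_0$. So by the Cauchy--Schwarz inequality, the other terms of $\ddc\phi$ are at least $-\frac c2\eta-C\pi^*\om_0$. Therefore for small $\ep>0$, independently of $\beta$,
\[
\Theta=\pi^*\om_\beta+\ep\,\ddc\phi\ge\tfrac12c\ep\,\eta
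\]
away from the exceptional set. This form has local potentials which extend continuously across the exceptional set. So it extends to an adapted closed current on $X^\circ$, satisfying the same inequality, in the class $\pi^*[\om_0]-\ep[D]$.

We now use Richberg's regularization \cite[\S I.5.E]{Dema}. Cover $X$ by finitely many charts, each the product of a set $W$ with a coordinate ball in $Z$. On each chart let $h_i$ be a continuous potential for $\Theta$. We can choose it so that translation by $\langle\sigma\rangle$ changes it by an affine function on $V^H$, near each point of a stratum $\sigma$. Let $h_i'$ be its convolution with a radial mollifier of small support. Then $h_i'-h_i$ is adapted, and uniformly small on slightly smaller charts.

Choose adapted smooth $b_i\le 0$ on the charts, equal to $-1$ near their frontiers, whose zero sets cover $X$. Let $\psi$ be the regularized maximum of the functions $h_i'-h_i+\delta b_i$. Take $\delta$ small, and then the mollifier and the regularizing parameter much smaller. Richberg's argument shows that $\om=\Theta+\ddc\psi$ is smooth and at least $\frac14c\ep\,\eta$. As $\psi$ is adapted, so is $\om$. Thus $\om$ is a b-K\"ahler form on $X$.

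\subsubsection{Balancing}

Normalize $\Omega_0$ so that $\mu=\om_0^n$. Suppose $\Ga_\sigma$ is trivial, with $F$ the corresponding face. Then $M_F=A$, and no $\alpha_s$ vanishes on $\sigma$, so that $\om=\om_0+\ddc\psi_F$ on $M_F$ for some $\psi_F\in C^\infty(F)$. As $\Ga$ is faithful on $\R^k$, this applies to all cones of dimension $k$. So Definition \ref{bal}(ii) holds, and the Ricci-flat form on each minimal face is $\om_0$. If instead $\dim\sigma=k-1$, taking $\tilde u=-\psi_F$ gives $m(F)=0$.

Otherwise, if $\dim\sigma=k-1$ then $\Ga_\sigma=\{1,s\}$ for a reflection $s$, and $F$ has connected boundary. The singularities $\C^{d}/\{\pm1\}$ with $d>2$ have no crepant resolution, and $\C^2/\{\pm1\}$ has only one. So $M_F$ is the blow-up of $A/\{1,s\}$ along its singular locus.

Each component of the fixed set of $s$ in $A$ is the product of a torus with the mirror. Its points with stabilizer exactly $\{1,s\}$ are the complement of a proper analytic subset, and so are connected. Hence $D$ has a single multiplicity over it. Therefore all the $(k-1)$-cones $\sigma$ in the mirror of $s$ give the same manifold $M_F$, and the resulting forms $\om$ differ by $\ddc$ of smooth functions on $F$. So they have the same mass.

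On $M_F$, the terms of $\ell$ from the other reflections are linear, and do not contribute to $\om$. By Lemma \ref{mass} with $\tau=|\alpha_s\circ t|$, we get $m(F)=m_s+c_s\beta_s$. Here $m_s$ and $c_s>0$ are independent of $\beta$, and depend only on the conjugacy class of $s$. Taking $\beta_s=-m_s/c_s$ makes $X$ balanced, and Theorem \ref{main} gives the Ricci-flat metric $\om_u$.

\subsubsection{The hyperk\"ahler case}

Let $\varsigma$ be the $\Ga$-invariant holomorphic symplectic form of the flat hyperk\"ahler structure. It extends to a holomorphic form on $X^\circ$ by \cite{Stee}. This is adapted, and $\varsigma^{n/2}$ is a constant multiple of $\Omega$. By the inequality of arithmetic and geometric means, $|\varsigma|^2\ge c_0$ for any Hermitian metric with volume form $\mu$, where $c_0$ is the value of $|\varsigma|^2$ for $\om_0$.

For the metric $\om_u$, the function $|\varsigma|^2$ is continuous on $X$, and equals $c_0$ on the minimal faces. Suppose it equals $c_0$ on the boundary of a face $F$. On $Z_F$ the metric is Ricci-flat, so Bochner's formula shows that the Laplacian of $|\varsigma|^2$ is a positive multiple of $|\nabla\varsigma|^2$. By the maximum principle $|\varsigma|^2\le c_0$ on $F$. So $|\varsigma|^2=c_0$ on $F$, and $\nabla\varsigma=0$ on $Z_F$. By descending induction on the codimension, this holds for $F=X$. Hence $\om_u$ is hyperk\"ahler.\hfill$\square$

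\end{document}
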